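\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,fullpage,cite}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Sparse Signal Recovery from a Nearly Optimal Number of\\ Fourier Magnitudes via Radial Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a sparse signal $x\in\C^n$ from samples of the magnitude of its oversampled Fourier transform, with no masks and no reference signal. For random signals with $s$ nonzero entries, the known efficient algorithms need order $s^2$ samples and are guaranteed to work only for $s$ below $\sqrt n$. We remove both restrictions. We give a polynomial-time algorithm that recovers a random sparse signal, up to the trivial ambiguities, from $s(\log n)^{O(1)}$ nonadaptive samples, for sparsity as large as $n/(\log n)^{O(1)}$. Both bounds are optimal up to logarithmic factors. If every intensity is perturbed by at most $\sigma\le(\log n)^{-O(1)}$, the $\ell_1$ error is at most $\sigma(\log n)^{O(1)}$. The result covers Bernoulli--Gaussian, nonnegative and binary signals, as well as images. The algorithm factors the autocorrelation polynomial on a circle inside the unit disc, where only a few entries of the signal matter. It then follows this factorization out to the unit circle by $\ell_1$-penalized Newton steps.
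\end{abstract}

\section{Introduction}
\subsection{Fourier phase retrieval problem}
Identify a signal $x=(x_0,\ldots,x_{n-1})\in\C^n$ with the polynomial $x(z)=\sum_jx_jz^j$. Let $N=4n$ and let $\T$ be the set of $N$-th roots of unity. Fourier phase retrieval asks for $x$ given the intensities
\begin{equation}\label{eq:data}
y_\zeta=|x(\zeta)|^2+\varepsilon_\zeta,\qquad |\varepsilon_\zeta|\le\sigma,\qquad \zeta\in\Gamma,
\end{equation}
where $\Gamma\subseteq\T$ is a set of $m$ frequencies. This is the measurement model of far-field diffraction imaging. The intensities are unchanged by a global phase, by a shift, and by the conjugate reversal $x^*_j=\overline{x_{n-1-j}}$. Recovery is always understood up to these three trivial ambiguities.

In practice the problem is attacked by projection methods \cite{fienup82} or by local search \cite{gespar}, neither of which has a recovery guarantee. Most of the theory instead replaces the Fourier vectors by Gaussian vectors, or inserts masks in front of the signal. With masks, $O(s\log n)$ intensities suffice for $s$-sparse signals under mild conditions \cite{yapar}. The plain model \eqref{eq:data} is much less well understood.

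\subsection{Sparse Fourier phase retrieval}
Suppose that $x$ has about $s$ nonzero entries. For Gaussian measurements, Cai, Li, Lu and You \cite{clly} show that hard thresholding pursuit converges locally from $O(s\log(n/s))$ samples, while its initialization takes $O(s^2\log n)$. Low-degree lower bounds suggest that the quadratic dependence is unavoidable in that model \cite{arpino}. The paper \cite{clly} ends with the problem of finding efficient algorithms for Fourier sampling.

The closest results on that problem are due to Jaganathan, Oymak and Hassibi. Their two-stage algorithm recovers a signal with random support from the full Fourier magnitude when $s=O(n^{1/2-\epsilon})$, and a variant is robust to noise when $s=O(n^{1/4-\epsilon})$ \cite{joh17}. In \cite{joh13} they show that $O(s^2\log n)$ random frequencies suffice for $s=o(\sqrt n)$. They suggest there that a nonconvex program might need only $O(s\log n)$ frequencies, and they leave a tractable method open. Methods of Prony type also use order $s^2$ samples \cite{beinert,baechler}. For integer signals with complete and exact data one can factor polynomials over the integers \cite{lemke}, but this does not apply to general amplitudes.

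Thus two barriers have remained: $m\gtrsim s^2$ and $s\lesssim\sqrt n$. The second is pointed out in \cite{huangxu}, and the recent paper \cite{zhang} still quotes $n^{1/2-\epsilon}$ for oversampled data. For periodic data, \cite{ghosh,zhang} prove stability estimates, but these do not come with an efficient algorithm.

\subsection{Our Contributions}
We give an algorithm that passes both barriers. Let each entry of $x$ be nonzero with probability $s/n$, independently. The nonzero values may be Gaussian, all equal to one, or arbitrary fixed complex numbers of modulus about one. Theorem~\ref{thm:main} shows that there is an absolute constant $c$ with the following property. If
$$
(\log n)^c\le s\le n/(\log n)^c\qquad\text{and}\qquad \sigma\le(\log n)^{-c},
$$
then, with probability $1-o(1)$, the signal is recovered in polynomial time from
$$
m\le s(\log n)^c
$$
intensities, with $\ell_1$ error at most $\sigma(\log n)^c$ plus a term that decays doubly exponentially in the number of iterations. The frequencies are chosen before any data are seen, and the noise may be adversarial. The constant $c$ produced by the proof is large, so the result is an asymptotic one.

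\begin{center}
\begin{tabular}{lccc}
\hline\hline
Method & Samples & Sparsity & Noise guarantee\\
\hline
Two-stage algorithm \cite{joh17} & $2n$ & $n^{1/2-\epsilon}$ & for $s\le n^{1/4-\epsilon}$\\
Subsampled version \cite{joh13} & $O(s^2\log n)$ & $o(\sqrt n)$ & none stated\\
This paper & $s(\log n)^{O(1)}$ & $n/(\log n)^{O(1)}$ & whole range\\
\hline\hline
\end{tabular}
\end{center}
The noise model of \cite{joh17} differs from \eqref{eq:data}, as it is phrased through insertions and deletions in the support of the autocorrelation.

There are two main ingredients. The first is a continuation in the radius of the circle on which the autocorrelation is evaluated. A smaller radius makes each evaluation use more intensities, but leaves proportionally fewer unknowns, so that every radius costs about $s$ samples. The second is a null space property for the linearized problem (Proposition~\ref{prop:nsp}). It does not follow from a restricted isometry property, because the linearized operator has null vectors as sparse as the signal. The operator also depends on the support that is to be recovered.

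Several ideas come from earlier work. Reading a signal inward from the ends of its autocorrelation goes back to \cite{fienup83,hayes,skiena}, where it is done one entry at a time with complete data. Our initialization uses the intersection step of \cite{joh17}. Each Newton step is a Gauss--Newton step for a convex composite problem \cite{burke}, analyzed by the usual null space argument \cite{foucart}. Two lemmas combine Maurey's empirical method with dyadic level sets, in the spirit of \cite{rv,haviv}.

\subsection{Notations and outline}
We do not distinguish between a polynomial and its coefficient vector. For a set $J$, $f_J$ keeps the coefficients of $f$ indexed by $J$, and $f_{<L}$ keeps those of index less than $L$. For $0<r\le1$ let
$$
\|f\|_{1,r}=\sum_jr^j|f_j|,\qquad \ip{f}{g}_r=\sum_jr^{2j}f_j\overline{g_j},\qquad \|(f,g)\|_{1,r}=\|f\|_{1,r}+\|g\|_{1,r}.
$$
The subscript $r$ is omitted when $r=1$. Note that $|f(z)|\le\|f\|_{1,r}$ for $|z|=r$. We write $\dist(\hat x,x)$ for the minimum of $\|\hat x-x'\|_1$ over all $x'$ obtained from $x$ by the trivial ambiguities, with signals extended by zero to $\mathbb Z$. We put $p=s/n$. Logarithms are natural, and $C$ denotes an absolute constant that may change from line to line.

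Section~\ref{sec:alg} describes the algorithm and Section~\ref{sec:theory} states the guarantees. Section~\ref{sec:examples} gives examples. All proofs are in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusion} lists what remains open.

\section{Algorithms}\label{sec:alg}
The algorithm has an initialization stage and a refinement stage. This section describes the sampling scheme and the refinement. The initialization is given in Section~\ref{sec:global}.

\subsection{Autocorrelation Algorithms}
Let $(u,v)$ be either $(x,x^*)$ or $(x^*,x)$. We call this choice a \emph{labeling}. The autocorrelation polynomial $Q=uv$ satisfies
\begin{equation}\label{eq:Q}
Q(\zeta)=\zeta^{n-1}|x(\zeta)|^2,\qquad |\zeta|=1.
\end{equation}
The algorithms of \cite{joh13,joh17,beinert,baechler} first compute $Q$ and then deduce the support of $x$ from the support of $Q$. Both barriers arise here. The polynomial $Q$ has about $s^2$ terms, and for $s\gg\sqrt n$ almost all of its coefficients are nonzero.

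The lowest coefficients of $Q$ behave differently. They involve only the first few nonzero entries of $u$ and $v$, and they are sparse whenever $p$ is small. On the circle $|z|=e^{-1/\ell}$, the values of $u$ and $v$ are essentially determined by about $p\ell$ nonzero entries. We therefore factor $Q$ on a sequence of such circles, with $\ell$ increasing to $n$.

\subsection{The Proposed Algorithm}
\paragraph{Evaluation inside the disc.}
For an integer $\ell$ with $10\log n\le\ell\le n$, put $r=e^{-1/\ell}$, $\nu=\lceil4\log n\rceil$, $\beta=\lfloor\ell/\nu\rfloor$, and
$$
\psi(z)=\Big(\frac1\beta\sum_{j=0}^{\beta-1}z^j\Big)^{\nu},\qquad
\omega_\ell(\xi)=\frac{\psi(\xi)}{N\psi(r)}\cdot\frac{1-r^N}{1-r/\xi},\qquad
\A_\ell=\{\xi\in\T:|\arg\xi|\le e\pi/\beta\}.
$$
For $\zeta\in\T$ define
\begin{equation}\label{eq:Y}
Y_\ell(\zeta)=\sum_{\xi\in\A_\ell}\omega_\ell(\xi)\,(\zeta\xi)^{n-1}y_{\zeta\xi}.
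\end{equation}
This uses $O(n\log n/\ell)$ consecutive intensities. Lemma~\ref{lem:filter} shows that it approximates $Q(r\zeta)$.

\paragraph{The frequencies.}
The scheme has one parameter $P$, which is a power of $\log n$ in the examples above. Let
$$
\ell_0=\lceil P^3/p\rceil,\qquad \ell_{i+1}=\min\{n,\ \ell_i+\lfloor\ell_i/\log n\rfloor\},\qquad L_i=\min\{n,\lceil5\ell_i\log n\rceil\}.
$$
Let $T$ be the first index with $\ell_T=n$, so that $T\le C\log^2n$. The radii are $r_i=e^{-1/\ell_i}$ for $i<T$, and $r_T=1$. Let $\Omega_i$ be a list of $\lceil P^3p\ell_i\rceil$ uniformly random points of $\T$. For the initialization, put $H=3L_0$ and let $\Omega_*$ be a list of $\lceil P^{57}\rceil$ such points. All points are independent of each other and of $x$. We measure at
\begin{equation}\label{eq:Gamma}
\Gamma=(\Omega_*\cdot\A_H)\ \cup\ \bigcup_{i<T}(\Omega_i\cdot\A_{\ell_i})\ \cup\ \Omega_T .
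\end{equation}
Thus $\Gamma$ consists of a few long arcs, more arcs of intermediate length, and many single frequencies.

\paragraph{The Newton step.}
The initialization finds the lowest degree $t_0$ that occurs in $Q$. The data on the $i$-th circle are estimates of $z^{-t_0}Q(z)$ at the points $z=r_i\zeta$, $\zeta\in\Omega_i$:
$$
D_i(z)=z^{-t_0}Y_{\ell_i}(\zeta)\quad(i<T),\qquad D_T(z)=z^{n-1-t_0}y_z .
$$
Given approximate factors $(F,G)$, we linearize the equation $F'G'=D_i$ at $(F,G)$ and solve
\begin{equation}\label{eq:newton}
\begin{aligned}
\mathop{\mathrm{minimize}}_{\deg F',\,\deg G'<L_i}\quad&\|(F',G')\|_{1,r_i}+2P\max_{z\in r_i\Omega_i}\big|(GF'+FG'-FG-D_i)(z)\big|\\
\text{subject to}\qquad&\ip{F'-W}{W}_{r_i}=0 .
\end{aligned}
\end{equation}
Here $W$ is the value of $F$ on arrival at the $i$-th circle. The constraint removes the scaling ambiguity $(\lambda F,\lambda^{-1}G)$.

\begin{algorithm}[hbt!]
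\caption{Radial Continuation for Sparse Fourier Phase Retrieval}\label{alg:main}
\begin{algorithmic}[1]
\STATE Input: intensities $\{y_\zeta\}_{\zeta\in\Gamma}$, parameters $s$ and $P$, iteration count $q\ge1$.
\STATE Compute $t_0$ and $(F,G)$ by (Init-1)--(Init-3) of Section~\ref{sec:global}.
\FOR{$i=0,1,\ldots,T$}
\STATE $W=F$
\STATE Replace $(F,G)$ by a minimizer of \eqref{eq:newton}. Do this once if $i<T$, and $q$ times if $i=T$.
\ENDFOR
\STATE Output $\hat x=F\sqrt{\|G\|_1/\|F\|_1}$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} solves $O(\log^2n)+q$ second-order cone programs in $O(n)$ variables, and it does not need to know $\sigma$. Each program can be solved within an additive error $\sigma'$ in a number of arithmetic operations polynomial in $n$ and $\log(1/\sigma')$. We state the results for exact minimizers. As noted in Section~\ref{sec:prooflocal}, an inexact solver only replaces $\sigma$ by $\sigma+\sigma'$.

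\section{Theoretical Results}\label{sec:theory}
Some assumption on the signal besides sparsity is necessary. If $f$ and $g$ have $\sqrt s$ terms each, then reversing and conjugating $g$ does not change the intensities of the $s$-sparse signal $fg$. We use the following random model, with a parameter $\Lambda\ge\log n$.
\begin{enumerate}
\item[(A1)] The entries $x_j$ are independent, $|x_j|\le1$, and $\Prob(x_j\ne0)\le p$.
\item[(A2)] For every $1\le\ell\le n$, both $\sum_{j<\ell}\E|x_j|^2$ and $\sum_{j<\ell}\E|x^*_j|^2$ are at least $p\ell/\Lambda$.
\item[(A3)] $\Prob(0<|x_j|<t)\le p\Lambda t$ for all $j$ and all $t>0$.
\end{enumerate}
The entries need not be centered or identically distributed. Condition (A2) says that the signal has energy near both of its ends.

Throughout the paper $n$ exceeds an absolute constant, and $P=\Lambda^{c_0+10}$, where $c_0$ is the absolute constant of Proposition~\ref{prop:nsp}. The two theorems and Lemma~\ref{lem:init} assume (A1)--(A3) and
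\begin{equation}\label{eq:range}
P^{60}\le s\le n/P^{60},\qquad \sigma\le P^{-60}.
\end{equation}
Probabilities refer to $x$ and to the random frequencies. The events do not depend on the noise, so the conclusions hold simultaneously for all noise allowed by \eqref{eq:data}.

\subsection{Local Convergence}
The derivative of $(a,b)\mapsto ab$ is $(g,h)\mapsto bg+ah$. It vanishes on every pair $(z^da,-z^db)$, and these pairs are as sparse as $(a,b)$. The next result shows that, once the scaling direction is excluded, every approximate null vector has little $\ell_1$ mass on the true support.

\begin{proposition}[Null space property]\label{prop:nsp}
There is an absolute constant $c_0\ge10$ for which the following holds. Let $x$ satisfy (A1) and (A2). Let $1\le\ell\le L\le\min\{n,\Lambda^2\ell\}$ be integers. Let $\rho_j\in[0,1]$ be weights with $\rho_j\ge1/e$ for $j<\ell$ and $\rho_j=0$ for $j\ge L$. Let $\Omega$ consist of $M$ independent uniform points of $\T$, independent of $x$. Put
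$$
a_j=\rho_jx_j,\qquad b_j=\rho_jx^*_j,\qquad k=p\ell,\qquad \delta=\sqrt p+1/\sqrt k+\sqrt{k/M}.
$$
Then, with probability at least $1-n^{-2}$, all polynomials $g,h$ of degree less than $N$ satisfy
\begin{equation}\label{eq:nsp}
\|g_{\supp a}\|_1+\|h_{\supp b}\|_1\le\Lambda^{c_0}\Big(\max_\Omega|bg+ah|+|\ip{g}{a}|+\delta\|(g,h)\|_1\Big).
\end{equation}
\end{proposition}

For a given labeling, let $d_u$ and $d_v$ be the positions of the first nonzero entries of $u$ and $v$, so that $t_0=d_u+d_v$. The targets on the $i$-th circle are
$$
U^{(i)}=z^{-d_u}u_{<L_i},\qquad V^{(i)}=z^{-d_v}v_{<L_i},\qquad w_i(\lambda)=\big(\lambda U^{(i)},\lambda^{-1}V^{(i)}\big).
$$
Let $\eta_i=\max_{r_i\Omega_i}|D_i-U^{(i)}V^{(i)}|$ be the error in the data.

\begin{theorem}[Local convergence]\label{thm:local}
With probability at least $1-1/n$, the following holds for both labelings and all $0\le i\le T$.
\begin{enumerate}
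\item[(a)] $\eta_i\le P^{-8}$, and $\eta_T\le\sigma$.
\item[(b)] Suppose that $F,G$ have degree less than $L_i$, and that
$$
\|(F,G)-w_i(\lambda)\|_{1,r_i}\le P^{-5}\quad\text{for some $\lambda$ with}\quad(2\Lambda)^{-1}\le|\lambda|\le2\Lambda .
$$
Fix $W=F$ and iterate \eqref{eq:newton}. Then there is $\lambda'$ with $|\lambda'/\lambda-1|\le P^{-4}$ such that the distance $E_q$ from the $q$-th iterate to $w_i(\lambda')$, in the norm $\|\cdot\|_{1,r_i}$, satisfies
$$
E_0\le P^{-4},\qquad E_{q+1}\le8P(\eta_i+E_q^2)\le P^{-6}\quad\text{for all }q\ge0.
$$
\end{enumerate}
\end{theorem}

One step therefore ends well inside the basin of attraction. This leaves room to enlarge the radius, and errors do not accumulate from one circle to the next.

\subsection{Initialization and Recovery Guarantees}\label{sec:global}
On the first circle only $P^{O(1)}$ nonzero entries matter, and their pairwise sums of positions are distinct. We can afford to find them by the quadratic method.
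\begin{enumerate}
\item[(Init-1)] With $r_*=e^{-1/H}$, let $\hat Q_t$ be the average of $Y_H(\zeta)(r_*\zeta)^{-t}$ over the list $\Omega_*$, for $0\le t<H$. Let $t_0$ be the smallest $t$ with $|\hat Q_t|\ge P^{-10}/2$, and put $\D=\{t-t_0:|\hat Q_t|\ge P^{-10}/2\}$.
\item[(Init-2)] Let $d$ be the smallest positive element of $\D$, and put $\sS_G=\{j\in\D:j<L_0,\ j+d\in\D\}$. Let $d'$ be the smallest positive element of $\sS_G$, and put $\sS_F=\{j\in\D:j<L_0,\ j+d'\in\D\}$.
\item[(Init-3)] Put $F=\gamma\sum_{j\in\sS_F}\hat Q_{t_0+j}z^j$ and $G=(\gamma\hat Q_{t_0})^{-1}\sum_{j\in\sS_G}\hat Q_{t_0+j}z^j$, where $\gamma>0$ is chosen so that $\|F\|_{1,r_0}=\|G\|_{1,r_0}$.
\end{enumerate}

\begin{lemma}\label{lem:init}
With probability at least $1-1/(2\Lambda)$, these steps find $t_0$ correctly, and for one of the two labelings
$$
\|(F,G)-w_0(\lambda)\|_{1,r_0}\le P^{-5}\quad\text{for some $\lambda$ with}\quad\Lambda^{-1}\le|\lambda|\le\Lambda .
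$$
\end{lemma}

Together with local convergence, this gives the main result.

\begin{theorem}[Recovery guarantee]\label{thm:main}
Let $x$ satisfy (A1)--(A3), let $P=\Lambda^{c_0+10}$, and assume \eqref{eq:range}. The set \eqref{eq:Gamma} contains $m\le P^{60}s$ frequencies. With probability at least $1-1/\Lambda$, for every noise allowed by \eqref{eq:data} and every $q\ge1$, the output of Algorithm~\ref{alg:main} satisfies
$$
\dist(\hat x,x)\le16P^2\sigma+2^{-2^q}.
$$
\end{theorem}

Without noise, $q=O(\log\log n)$ steps bring the error below $n^{-5}$. By (A3), all nonzero entries of $x$ have modulus at least $n^{-3}$, except with probability $1/n$. Thresholding $\hat x$ at $n^{-4}$ then gives the exact support, up to shift and reversal.

\section{Examples and discussions}\label{sec:examples}
\paragraph{Signal models.}
Let $x_j=\chi_j\xi_j$, where the $\chi_j$ are independent Bernoulli variables with mean $p$. If the $\xi_j$ are fixed complex numbers with $1/\kappa\le|\xi_j|\le1$, the assumptions hold with $\Lambda=\max\{\kappa^2,\log n\}$. This includes binary and nonnegative signals.

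Next let the $\xi_j$ be independent real or complex standard Gaussians divided by $\sqrt{6\log n}$. Setting the entries of modulus greater than one to zero changes the signal with probability at most $2n^{-2}$. The modified signal satisfies the assumptions with $\Lambda=7\log n$.

In both cases a larger $\Lambda$ may be used to lower the failure probability.

\paragraph{Images.}
Let $X$ be an array on $\{0,\ldots,n_1-1\}^d$ whose pixels satisfy (A1), (A3) and $\E|X_{\mathbf j}|^2\ge2^dp/\Lambda$. Place the pixel $\mathbf j$ at position $\iota(\mathbf j)=\sum_lj_l(2n_1)^{l-1}$ of a vector $x$ of length $n=\iota(n_1-1,\ldots,n_1-1)+1$. Then $x(\zeta)=X(\zeta,\zeta^{2n_1},\ldots)$ is a sample of the $d$-dimensional Fourier transform, and reversing $x$ reflects $X$.

Write an index in base $2n_1$ and reduce each digit modulo $n_1$. This map is at most $2^d$-to-one, and it sends each index to a pixel position that is no larger. Hence (A2) holds and Theorem~\ref{thm:main} applies.

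Once the error is below half the largest modulus of a pixel, the largest entry of $\hat x$ lies at a true pixel. Since $\iota$ is injective on the integer points of $(-n_1,n_1)^d$, reading $\hat x$ at the corresponding offsets from that entry recovers $X$ up to the trivial ambiguities, with no larger error.

\paragraph{Optimality.}
For continuous amplitudes, order $s$ samples are needed by a dimension count. The dependence on $\sigma$ is also sharp up to logarithmic factors. Indeed, a typical Bernoulli--Gaussian signal has $\max_\T|x|^2$ and $\|x\|_1$ both of order $s$, up to such factors. Replacing $x$ by $(1-t)x$ changes the intensities and the signal by about $ts$ each.

\paragraph{Complete data.}
If all intensities on the usual grid of $2n$ frequencies are given, trigonometric interpolation yields the values on $\T$ and multiplies $\sigma$ by $O(\log n)$. Theorem~\ref{thm:main} therefore applies to the classical setting of \cite{joh17} as well.

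\section{Proofs}\label{sec:proofs}
Section~\ref{sec:lemmas} collects the tools, and Section~\ref{sec:proofnsp} proves the null space property. The remaining subsections deduce the results of Section~\ref{sec:theory} in order. Since $n$ is large, $\Lambda$ exceeds any absolute constant that appears.

\subsection{Key Lemmas}\label{sec:lemmas}
We use three standard inequalities. The first is Bernstein's inequality in a crude form. Let $Z_j$ be independent complex variables with $|Z_j|\le\kappa$. With probability at least $1-n^{-10}$,
\begin{equation}\label{eq:bern}
\Big|\sum_j(Z_j-\E Z_j)\Big|\le C\Big(\Big(\sum_j\E|Z_j|^2\Big)^{1/2}+\kappa\Big)\log n .
\end{equation}
For $Z_j\ge0$ this implies $\sum_jZ_j\le C(\sum_j\E Z_j+\kappa)\log n$.

\begin{proposition}[{Talagrand; see \cite[Theorem 2.1.13]{tao}}]\label{prop:tal}
Let $x\in\C^n$ have independent entries of modulus at most one, and let $Z:\C^n\to\mathbb R$ be convex and $1$-Lipschitz. Then $\Prob(|Z(x)-\E Z(x)|\ge t)\le Ce^{-t^2/C}$ for all $t>0$.
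\end{proposition}

\begin{proposition}[{Symmetrization and contraction; see \cite[Section 6.1 and Theorem 4.12]{lt}}]\label{prop:contr}
Let $\chi_i$ be independent Bernoulli variables, $\epsilon_i$ independent random signs, $\mathcal T$ a bounded set of real vectors, and $\phi\ge0$ convex and increasing. Then
$$
\E\,\phi\Big(\sup_{t\in\mathcal T}\Big|\sum_i(\chi_i-\E\chi_i)|t_i|\Big|\Big)\le\E\,\phi\Big(4\sup_{t\in\mathcal T}\Big|\sum_i\epsilon_i\chi_it_i\Big|\Big).
$$
\end{proposition}

The first lemma justifies \eqref{eq:Y}.

\begin{lemma}\label{lem:filter}
We have $|\A_\ell|\le Cn\log n/\ell$. If all $|x_j|\le1$, then $|Y_\ell(\zeta)-Q(e^{-1/\ell}\zeta)|\le C(\sigma+n^{-2})\log n$.
\end{lemma}
\begin{proof}
The first claim holds because $\beta\ge\ell/(2\nu)$. By Fourier inversion, a polynomial $f$ of degree less than $N$ satisfies
$$
f(r)=\frac1N\sum_{\xi\in\T}f(\xi)\sum_{t<N}(r/\xi)^t=\frac1N\sum_{\xi\in\T}f(\xi)\frac{1-r^N}{1-r/\xi}.
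$$
As $\deg\psi\le\ell\le n$, we may take $f(z)=Q(\zeta z)\psi(z)$. This gives $Q(r\zeta)=\sum_{\xi\in\T}\omega_\ell(\xi)Q(\zeta\xi)$.

We have $\psi(r)\ge r^\ell=1/e$, $(1-r^N)/(1-r)\le N$, and $|1-r/\xi|\ge|\arg\xi|/C$. Hence
$$
\sum_{\xi\in\T}\frac{1-r^N}{N\psi(r)|1-r/\xi|}\le C\log n .
$$
Also $|\psi|\le1$ on $\T$, and $|\psi(\xi)|\le(\pi/(\beta|\arg\xi|))^\nu\le n^{-4}$ outside $\A_\ell$. By \eqref{eq:Q}, the noise contributes at most $C\sigma\log n$. Since $|Q|\le n^2$ on $\T$, the omitted terms contribute at most $Cn^{-2}\log n$.
\end{proof}

The next lemma is Maurey's empirical method.

\begin{lemma}\label{lem:net}
Let $\varphi_1,\ldots,\varphi_{2N}$ be functions from $\T$ to $\C$ or $\C^2$, bounded by $K$, and let $0<\theta\le K$. There is a net of at most $\exp(C(K/\theta)^2\log^2n)$ functions such that every $\sum_jw_j\varphi_j$ with $\|w\|_1\le1$ is uniformly within $\theta$ of a member of the net.
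\end{lemma}
\begin{proof}
The sum is a convex combination of $0$, $\pm2\varphi_j$ and $\pm2\sqrt{-1}\varphi_j$. Average $\nu=\lceil C(K/\theta)^2\log n\rceil$ independent draws from this combination. By Hoeffding's inequality and a union bound over $\T$, the average is uniformly within $\theta$ of the sum with positive probability. There are at most $(8N+1)^\nu$ such averages.
\end{proof}

The last lemma bounds the $\ell_1$ mass that a matrix can put on a random set of rows.

\begin{lemma}\label{lem:rows}
Let $\chi_i$ be independent Bernoulli variables with means at most $p$. Let $B$ be a fixed complex matrix with $2N$ columns, such that $|B_{ij}|\le\kappa$ for all $i,j$ and $p\sum_i|B_{ij}|^2\le\kappa^2$ for all $j$. With probability at least $1-n^{-10}$,
$$
\sum_i\chi_i|(Bw)_i|\le2p\|Bw\|_1+C\kappa\log n\,\|w\|_1\qquad\text{for all }w .
$$
\end{lemma}
\begin{proof}
Let $Z$ be the supremum of $|\sum_i(\chi_i-\E\chi_i)|\mathrm{Re}(Bw)_i||$ over $\|w\|_1\le1$, and put $Z_j=\sum_i\epsilon_i\chi_iB_{ij}$. By Proposition~\ref{prop:contr},
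$$
\E e^{Z/(8\kappa)}\le\E e^{\max_j|Z_j|/(2\kappa)}\le\sum_j\sum_{\omega^4=1}\E e^{\mathrm{Re}(\omega Z_j)/\kappa}\le4\sum_j\prod_i\Big(1+\frac{p|B_{ij}|^2}{\kappa^2}\Big)\le8eN .
$$
The third inequality uses $\cosh t\le1+t^2$ for $|t|\le1$. By Markov's inequality, $Z\le C\kappa\log n$ except with probability $n^{-10}/2$. The same holds for imaginary parts. Add the two bounds and use $|t|\le|\mathrm{Re}\,t|+|\mathrm{Im}\,t|\le2|t|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nsp}}\label{sec:proofnsp}
The claim is trivial if $\delta>\Lambda^{-10}$. We may therefore assume that $k\ge\Lambda^{20}$ and $p\le\Lambda^{-20}$.

In this subsection $X\preceq Y$ means $X\le\Lambda^CY$ for an absolute constant $C$ that does not depend on $c_0$. For example, $pL\preceq k$ and $\log n\preceq1$. The abbreviation w.h.p.\ means with probability at least $1-Cn^{-8}$, which allows $O(n^2)$ uses of \eqref{eq:bern}. Indices of coefficients are taken modulo $N$. We write
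$$
\chi_i=\mathbf 1_{\{x_i\ne0\}},\qquad i^*=n-1-i,\qquad f^\circ=f-\E f,\qquad \Delta=(g,h),\qquad R=bg+ah .
$$
For $\sE\subseteq\T$, let $\mu(\sE)=|\sE|/N$ and $\ip{f}{f'}_\sE=N^{-1}\sum_{\zeta\in\sE}f(\zeta)\overline{f'(\zeta)}$, with seminorm $\|\cdot\|_\sE$. By Parseval's identity, $\ip{f}{f'}_\T=\ip{f}{f'}$.

\paragraph{Good frequencies.}
Each of the three functions
$$
\E a(\zeta),\qquad \E b(\zeta),\qquad \E\big[a^\circ(\zeta)\overline{b^\circ(\zeta)}\big]=\sum_j\rho_j\rho_{j^*}\E\big[(x_j^\circ)^2\big]\zeta^{2j-n+1}
$$
has at most $L$ nonzero Fourier coefficients, each of modulus at most $p$. Let $\G\subseteq\T$ be the deterministic set where all three have modulus at most $\sqrt k$. By Parseval's identity and Markov's inequality,
\begin{equation}\label{eq:bad}
\mu(\T\setminus\G)\le3p^2L/k\preceq p .
\end{equation}
The set $\G$ appears only in the analysis. By \eqref{eq:bern}, w.h.p.
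\begin{equation}\label{eq:basic}
\sum_{i<L}(\chi_i+\chi_{i^*})\preceq k,\qquad \max_\G|a|\le K,\qquad\max_\G|b|\le K,\qquad\text{where }K=\Lambda^3\sqrt k .
\end{equation}
Since $|\E x_j|^2\le p\,\E|x_j|^2$, we also have
\begin{equation}\label{eq:var}
\E|x_j^\circ|^2\ge\tfrac12\E|x_j|^2 .
\end{equation}

We prove three estimates. Each is homogeneous in $\Delta$, so in their proofs we take $\|\Delta\|_1=1$. The first passes from the sampled frequencies to all good frequencies.

\begin{lemma}\label{lem:sample}
W.h.p., $\|R\|_\G\preceq\max_\Omega|R|+\delta\|\Delta\|_1$ for all $\Delta$.
\end{lemma}
\begin{proof}
Condition on an $x$ that satisfies \eqref{eq:basic}. Consider the levels $\theta\in\{K,K/2,K/4,\ldots\}$ with $\theta\ge K/n$. For each level, apply Lemma~\ref{lem:net} with accuracy $\theta/4$ to the functions $\mathbf 1_\G z^jb$ and $\mathbf 1_\G z^ja$. Put $\mu_\theta=C(K/\theta)^2\log^2n/M$, with $C$ large.

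A fixed set of density greater than $\mu_\theta$ is missed by $\Omega$ with probability at most $e^{-M\mu_\theta}$. So w.h.p., at every level, each member $\Psi$ of the net with $\max_\Omega|\Psi|\le\theta/2$ has $\mu\{|\Psi|>\theta/2\}\le\mu_\theta$.

Let $\varrho=\max_\Omega|R|$. For a level $\theta\ge4\varrho$, apply this to the member that approximates $\mathbf 1_\G R$. We get $\mu\{\zeta\in\G:|R(\zeta)|>\theta\}\le\mu_\theta$. As $|R|\le K$ on $\G$, every point of $\G$ with $|R|>8\varrho+2K/n$ has $\theta<|R|\le2\theta$ for one of these levels. Therefore
$$
\|R\|_\G^2\le(8\varrho+2K/n)^2+\sum_\theta4\theta^2\mu_\theta\preceq\varrho^2+k/n^2+k/M\preceq\varrho^2+\delta^2 . 
$$
\end{proof}

The second estimate is a lower isometry bound, in the spirit of those for random convolutions \cite{kmr}. Its additive term makes it compatible with the sparse null vectors.

\begin{lemma}\label{lem:lower}
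W.h.p., $\sqrt k\,(\|g\|_\G+\|h\|_\G)\preceq\|R\|_\G+\|\Delta\|_1$ for all $\Delta$.
\end{lemma}
\begin{proof}
Consider the levels $\theta\in\{1,1/2,1/4,\ldots\}$ with $\theta\ge1/n$. For each level, apply Lemma~\ref{lem:net} with accuracy $\Lambda^{-4}\theta$ to the functions $(z^j,0)$ and $(0,z^j)$. These nets are deterministic. For a member $\Psi=(\Psi_1,\Psi_2)$, put
$$
\sE=\{\zeta\in\G:\theta/4\le|\Psi(\zeta)|\le2\theta\},\qquad Z(x)=\|b\Psi_1+a\Psi_2\|_\sE .
$$
The function $Z$ is convex and $4\theta$-Lipschitz in $x$. By (A2) and \eqref{eq:var}, both $a(\zeta)$ and $b(\zeta)$ have variance at least $k/(2e^2\Lambda)$. On $\G$ their covariance has modulus at most $\sqrt k$, which is much smaller. Hence $\E Z^2\ge\theta^2\mu(\sE)k/(C\Lambda)$.

Proposition~\ref{prop:tal} gives $\E Z\ge(\E Z^2)^{1/2}-C\theta$. It also shows that a deviation of size $C\Lambda^4\log n$ is unlikely enough for a union bound over the net, whose size is $\exp(C\Lambda^8\theta^{-2}\log^2n)$. So w.h.p., for all levels and all members,
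$$
Z\ge\theta\sqrt{\mu(\sE)k/(C\Lambda)}-C\Lambda^4\log n .
$$

Now let $\Psi$ approximate $\Phi(\zeta)=(g(\zeta),h(\zeta))$. By \eqref{eq:basic},
$$
Z\le\|R\|_\G+2K\Lambda^{-4}\theta\sqrt{\mu(\sE)}=\|R\|_\G+2\Lambda^{-1}\theta\sqrt{\mu(\sE)k}.
$$
Since $\Lambda$ is large, the two bounds give $\theta\sqrt{\mu(\sE)k}\preceq\|R\|_\G+1$. The set $\sE$ contains every point of $\G$ with $\theta/2<|\Phi|\le\theta$. Square and sum over the $O(\log n)$ levels. The remaining points have $|\Phi|\le1/n$ and contribute at most $k/n^2\le1$.
\end{proof}

The third estimate controls $g$ on the support, by correlating $R$ with shifts of a piece of $b$. Call an interval $J\subseteq[0,\lfloor\ell/2\rfloor)$ a \emph{window for $b$} if $\sum_{j\in J}\E|x^*_j|^2\ge k/(8\Lambda)$. Put
$$
\I(J)=\{0\le i<L:\ i^*\notin J\}.
$$
The polynomial $b_J$ does not depend on the entries $x_i$ with $i\in\I(J)$.

\begin{lemma}\label{lem:window}
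Fix a window $J$ for $b$. W.h.p., for all $\Delta$,
$$
\sum_{i\in\I(J)}\chi_i|g_i|\preceq\|R\|_\G+|\ip{h}{b_J}|+\delta\|\Delta\|_1 .
$$
\end{lemma}
\begin{proof}
Write $\I=\I(J)$, $f=b_J^\circ$ and $\tau=\E\|f\|_2^2$. By \eqref{eq:var}, $k/(C\Lambda)\le\tau\le k$. By \eqref{eq:bern}, w.h.p.\ $\max_\T|f|\preceq\sqrt k$. Parseval's identity then gives, for every function $\varphi$ on $\T$,
\begin{equation}\label{eq:bessel}
\sum_{i<N}|\ip{\varphi}{z^if}_\G|^2=\|\varphi\bar f\|_\G^2\preceq k\|\varphi\|_\G^2 .
\end{equation}

\emph{Decoupling.} We separate the selection of the index $i$ from the operator $\Delta\mapsto R$. Regard binary expansions of indices as vectors over $\mathbb F_2$. For each affine function on these vectors, let $I$ be its zero set in $\I$. This gives a list of at most $4n$ sets. For a uniformly chosen $I$ in the list, the events $\{i\in I\}$, $i\in\I$, have probability $1/2$ and are pairwise independent. Define
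$$
x^I_j=\begin{cases}\E x_j,&j\in I,\\ \E x_j+2x_j^\circ,&j\in\I\setminus I,\\ x_j,&j\notin\I.\end{cases}
$$
Form $a^I,b^I$ from $x^I$ in the way that $a,b$ are formed from $x$, and put $R^I=b^Ig+a^Ih$. For $i\in\I$, the average of $x^I$ over the sets containing $i$ is $x$ with $x_i$ replaced by $\E x_i$. Hence
$$
R=\avg_{I\ni i}R^I+a_i^\circ z^ih+b_{i^*}^\circ z^{i^*}g .
$$
Define a matrix $B^I$, with rows indexed by $I$, by $(B^I\Delta)_i=\ip{R^I}{z^if}_\G-\tau g_i$. It is independent of $(x_i)_{i\in I}$. Take the inner product of the last display with $z^if$ on $\G$, and sum absolute values over the $i\in\I$ with $\chi_i=1$. This gives
\begin{equation}\label{eq:four}
\begin{aligned}
\tau\sum_{i\in\I}\chi_i|g_i|\le{}&\underbrace{\sum_{i\in\I}\chi_i|\ip{R}{z^if}_\G|}_{\Sigma_1}
+\underbrace{2|\ip{h}{f}_\G|\sum_{i\in\I}\chi_i}_{\Sigma_2}\\
&+\underbrace{2\sum_{i\in\I}\chi_i|\ip{z^{i^*-i}g}{f}_\G|}_{\Sigma_3}
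+\underbrace{2\avg_I\sum_{i\in I}\chi_i|(B^I\Delta)_i|}_{\Sigma_4}.
\end{aligned}
\end{equation}

\emph{The term $\Sigma_1$.} The Cauchy--Schwarz inequality, \eqref{eq:basic} and \eqref{eq:bessel} give $\Sigma_1\preceq k\|R\|_\G$.

\emph{The term $\Sigma_2$.} Put $\gamma_d=\ip{z^d}{f}_\G$ and $\phi_d=N^{-1}\sum_{\zeta\notin\G}\zeta^d$. Then
$$
\gamma_d=\overline{f_d}-\sum_{j\in J}\overline{f_j}\,\phi_{d-j}.
$$
By \eqref{eq:bad}, $\max_d|\phi_d|\preceq p$ and $\sum_d|\phi_d|^2\preceq p$. The $f_j$ are independent and centered, with variance at most $p$. So by \eqref{eq:bern}, w.h.p.\ the sum above is $\preceq p$ in modulus for every $d$. Since $|f_d-(b_J)_d|\le p$, we obtain
\begin{equation}\label{eq:gamma}
\big|\gamma_d-\overline{(b_J)_d}\big|\preceq p\qquad\text{for all }d .
\end{equation}
As $\ip{h}{f}_\G=\sum_dh_d\gamma_d$, it follows that $\Sigma_2\preceq k(|\ip{h}{b_J}|+p)$.

\emph{The term $\Sigma_3$.} Since $\|g\|_1\le1$,
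$$
\Sigma_3\le2\max_j\sum_{i\in\I}\chi_i|\gamma_{j+n-1-2i}| .
$$
For fixed $j$ the indices $j+n-1-2i$ are distinct modulo $N$. We have $\sum_d|\gamma_d|^2\le\|f\|_2^2\preceq k$, and $|\gamma_d|\preceq1$ by \eqref{eq:gamma}. The $\gamma_d$ are independent of $(\chi_i)_{i\in\I}$. Conditioning on them and using \eqref{eq:bern}, we get w.h.p.\ $\Sigma_3\preceq p\sqrt{Lk}+1\preceq\delta k$.

\emph{The term $\Sigma_4$.} We check the hypotheses of Lemma~\ref{lem:rows}. Note that $|x_j^I|\le2\chi_j+p$ and $\E x^I=\E x$. By \eqref{eq:bern} and \eqref{eq:basic}, w.h.p., for every $I$,
\begin{equation}\label{eq:aI}
\|a^I\|_2+\|b^I\|_2+\max_\G|a^I|+\max_\G|b^I|\preceq\sqrt k .
\end{equation}
The entries of $B^I$ are
$$
\ip{z^jb^I}{z^if}_\G-\tau\mathbf 1_{\{i=j\}}\qquad\text{and}\qquad\ip{z^ja^I}{z^if}_\G .
$$
By \eqref{eq:bessel} and \eqref{eq:aI}, every column has Euclidean norm $\preceq k$.

To bound single entries, first replace $\G$ by $\T$. By the Cauchy--Schwarz inequality, \eqref{eq:bad} and \eqref{eq:aI}, this changes an entry by $\preceq\sqrt p\,k$. There are then two cases.
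\begin{itemize}
\item An entry of the first kind with $i=j$ becomes $\sum_{l\in J}b_l\overline{f_l}-\tau$, because $b^I=b$ on $J$. It has mean zero, so w.h.p.\ its modulus is $\preceq\sqrt k$.
\item Every other entry is bounded by a sum of at most $L$ products $(2\chi_l+p)(\chi_{l'}+p)$. The pairs $(l,l')$ have a fixed nonzero difference for the first kind, and a fixed sum for the second kind. At most one pair has $l=l'$, and it contributes at most $6$. The other pairs form a multigraph of degree at most two, so they split into three classes of disjoint pairs. Within a class the products are independent. By \eqref{eq:bern}, w.h.p.\ all these sums are $\preceq p^2L+1\preceq pk+1$.
\end{itemize}
Thus w.h.p.\ every $B^I$ satisfies the hypotheses of Lemma~\ref{lem:rows} with $\kappa=\Lambda^C\delta k$. For each $I$, condition on $(x_j)_{j\notin I}$, which determines $B^I$, and apply that lemma whenever its hypotheses hold. We find that w.h.p., for all $I$ and $\Delta$,
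$$
\sum_{i\in I}\chi_i|(B^I\Delta)_i|\preceq p\|B^I\Delta\|_1+\delta k .
$$
By \eqref{eq:aI} and Lemma~\ref{lem:lower}, $\|R^I\|_\G\preceq\sqrt k(\|g\|_\G+\|h\|_\G)\preceq\|R\|_\G+1$. Since $B^I$ has at most $L$ rows, \eqref{eq:bessel} gives
$$
p\|B^I\Delta\|_1\preceq p\tau+p\sqrt{Lk}\,\|R^I\|_\G\preceq\sqrt p\,k\,(\|R\|_\G+1).
$$
Hence $\Sigma_4\preceq k(\|R\|_\G+\delta)$.

Insert the four bounds in \eqref{eq:four} and divide by $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nsp}]
By (A2), the sum of $\E|x_j^*|^2$ over $j<\lfloor\ell/2\rfloor$ is at least $k/(3\Lambda)$, and each term is at most one. So there are two disjoint windows $J_1,J_2$ for $b$. Because $\ell\le n$, both $\I(J_1)$ and $\I(J_2)$ contain $[0,\lfloor\ell/2\rfloor)$, and their union is $[0,L)$.

The hypotheses and the set $\G$ are unchanged when $x$ and $x^*$ are exchanged. There are therefore two disjoint windows $J_1',J_2'$ for $a$, and for them Lemma~\ref{lem:window} holds with $(g,a)$ and $(h,b)$ exchanged. By \eqref{eq:bern}, w.h.p.\ $\|a_{J_1'}\|_2^2\ge k/(C\Lambda)$. We work on the intersection of all these events, which has probability at least $1-n^{-2}$.

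Given $\Delta$, put $\Xi=\|R\|_\G+\delta\|\Delta\|_1$ and
$$
\alpha=\ip{g}{a_{J_1'}}/\|a_{J_1'}\|_2^2,\qquad g'=g-\alpha a,\qquad h'=h+\alpha b .
$$
Then $bg'+ah'=R$ and $\ip{g'}{a_{J_1'}}=0$. Since $|\alpha|\preceq\|\Delta\|_1/k$ and $\|(a,b)\|_1\preceq k$, we have $\|(g',h')\|_1\preceq\|\Delta\|_1$. Apply Lemma~\ref{lem:window} to $(g',h')$ in three rounds, recalling that $|a_j|,|b_j|\le1$.
\begin{enumerate}
\item The window $J_1'$ shows that $h'$ has $\ell_1$ mass $\preceq\Xi$ on $\supp b\cap\I(J_1')$. As $\I(J_1')$ contains $J_1$ and $J_2$, both $|\ip{h'}{b_{J_1}}|$ and $|\ip{h'}{b_{J_2}}|$ are $\preceq\Xi$.
\item The windows $J_1$ and $J_2$ now give $\|g'_{\supp a}\|_1\preceq\Xi$. In particular $|\ip{g'}{a_{J_2'}}|\preceq\Xi$.
\item The window $J_2'$, together with the first round, gives $\|h'_{\supp b}\|_1\preceq\Xi$.
\end{enumerate}
Finally, $\alpha\|a\|_2^2=\ip{g}{a}-\ip{g'}{a}$, so $|\alpha|\,\|(a,b)\|_1\preceq|\ip{g}{a}|+\Xi$. Hence the left side of \eqref{eq:nsp} is $\preceq|\ip{g}{a}|+\Xi$. Lemma~\ref{lem:sample} now gives \eqref{eq:nsp} for a large enough absolute constant $c_0$.
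\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:prooflocal}
For each $i$ and each labeling, apply Proposition~\ref{prop:nsp} to $u$, with $\ell=\ell_i$, $L=L_i$, $\Omega=\Omega_i$, and $\rho_j=r_i^j$ for $j<L_i$. Here $k=p\ell_i\ge P^3$ and $M\ge P^3k$, so $\delta\le3P^{-3/2}\le1/(8P)$. By (A1), (A2) and \eqref{eq:bern}, we may also assume that for every $i$
\begin{equation}\label{eq:norms}
k/(C\Lambda)\le\|a\|_2^2\le\|a\|_1\le Ck,\qquad k/(C\Lambda)\le\|b\|_2^2\le\|b\|_1\le Ck,
\end{equation}
and that
\begin{equation}\label{eq:two}
\text{each of $u$ and $v$ has at least two nonzero entries of index less than $\ell_0/2$.}
\end{equation}
For \eqref{eq:two}, note that the expected number of such entries is at least $P^3/(3\Lambda)$. The total failure probability is at most $C(T+1)n^{-2}\le1/n$. By \eqref{eq:two}, $t_0\le\ell_0$ and $r_i^{t_0}\ge1/e$.

\begin{proof}[Proof of Part (a)]
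For $i=T$ we have $L_T=n$, so $\eta_T\le\sigma$ by \eqref{eq:Q}. For $i<T$, each coefficient dropped in $u_{<L_i}$ or $v_{<L_i}$ has weight at most $n^{-5}$. Hence $|uv-u_{<L_i}v_{<L_i}|\le2n^{-3}$ on $|z|=r_i$. With Lemma~\ref{lem:filter} and \eqref{eq:range}, this gives $\eta_i\le C(\sigma+n^{-2})\log n\le P^{-8}$.
\end{proof}

\begin{proof}[Proof of Part (b)]
Write $r=r_i$, $U=U^{(i)}$ and $\|\cdot\|=\|\cdot\|_{1,r}$.

We first choose $\lambda'$ so that $w_i(\lambda')$ is feasible for \eqref{eq:newton}. The weighted coefficients $r^j|W_j|$ are at most $3\Lambda$. By \eqref{eq:norms}, $|\ip{\lambda U}{W}_r|\ge k/(C\Lambda^3)$ and $\|w_i(\lambda)\|\le C\Lambda k$. Define $\lambda'$ by $\ip{\lambda'U-W}{W}_r=0$. Then
$$
\Big|\frac{\lambda'}{\lambda}-1\Big|=\frac{|\ip{W-\lambda U}{W}_r|}{|\ip{\lambda U}{W}_r|}\le\frac{C\Lambda^4}{kP^5}\le P^{-4},\qquad E_0\le P^{-5}+C\Lambda^5P^{-5}\le P^{-4}.
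$$

Write $w^\natural=(F^\natural,G^\natural)=w_i(\lambda')$, and let $\sS$ be the support of this pair. For a pair $\Delta=(g,h)$ of degree less than $L_i$, apply \eqref{eq:nsp} to
$$
\tilde g(\zeta)=(\lambda')^{-1}(r\zeta)^{d_u}g(r\zeta),\qquad\tilde h(\zeta)=\lambda'(r\zeta)^{d_v}h(r\zeta).
$$
We have $(b\tilde g+a\tilde h)(\zeta)=(r\zeta)^{t_0}(G^\natural g+F^\natural h)(r\zeta)$ and $|\ip{\tilde g}{a}|\le|\lambda'|^{-2}|\ip{g}{F^\natural}_r|$. Since $(3\Lambda)^{-1}\le|\lambda'|\le3\Lambda$, the change of variables costs a factor of at most $C\Lambda^3$. Therefore
\begin{equation}\label{eq:nsp2}
\|\Delta_\sS\|\le P\Big(\max_{r\Omega_i}|G^\natural g+F^\natural h|+|\ip{g}{F^\natural}_r|\Big)+\tfrac18\|\Delta\| .
\end{equation}

Now let $(F,G)$ be the $q$-th iterate, and assume inductively that $E_q\le P^{-4}$. Let $\res(\cdot)$ denote the maximum in the objective of \eqref{eq:newton}. The identity
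$$
GF^\natural+FG^\natural-FG=F^\natural G^\natural-(F^\natural-F)(G^\natural-G)
$$
gives $\res(w^\natural)\le\eta_i+E_q^2$.

Let $w^+$ be the next iterate and put $\Delta=(g,h)=w^+-w^\natural$. On $r\Omega_i$ we have $|Gg+Fh|\le\res(w^+)+\res(w^\natural)$, and replacing $(F,G)$ by $w^\natural$ changes the left side by at most $E_q\|\Delta\|$. Both $w^+$ and $w^\natural$ are feasible, so $\ip{g}{W}_r=0$ and $|\ip{g}{F^\natural}_r|\le E_0\|\Delta\|$. Thus \eqref{eq:nsp2} yields
$$
\|\Delta_\sS\|\le P\big(\res(w^+)+\res(w^\natural)\big)+\tfrac14\|\Delta\| .
$$
The triangle inequality gives $\|w^+\|\ge\|w^\natural\|+\|\Delta\|-2\|\Delta_\sS\|$. By optimality of $w^+$,
$$
\|\Delta\|+2P\res(w^+)\le2\|\Delta_\sS\|+2P\res(w^\natural)\le\tfrac12\|\Delta\|+2P\res(w^+)+4P\res(w^\natural).
$$
Hence $E_{q+1}=\|\Delta\|\le8P(\eta_i+E_q^2)\le16P^{-7}\le P^{-6}$, which closes the induction.
\end{proof}

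If $w^+$ is feasible but only $\sigma'$-optimal, the bound on $E_{q+1}$ increases by $2\sigma'$. This is less than the effect of adding $\sigma'$ to $\eta_i$, which justifies the remark after Algorithm~\ref{alg:main}.

\subsection{Proof of Lemma \ref{lem:init}}
By \eqref{eq:range}, $1\le pH\le CP^3\log n$ and $H\le n/2$. Hence the entries of $u_{<H}$ and $v_{<H}$ are jointly independent. Let $A$ and $B$ be their supports. Besides \eqref{eq:norms} and \eqref{eq:two}, we need three events.
\begin{itemize}
\item \emph{All nonzero entries of $u_{<H}$ and $v_{<H}$ have modulus at least $P^{-5}$.} By (A3), this fails with probability at most $2Hp\Lambda P^{-5}\le\Lambda/P$.
\item \emph{There is no relation $\sum_{\alpha\in A}c_\alpha\alpha+\sum_{\beta\in B}c'_\beta\beta=0$ with integer coefficients satisfying $1\le\sum|c_\alpha|+\sum|c'_\beta|\le6$.} In a relation involving $j$ entries, the coefficients and $j-1$ of the positions determine the last position. The failure probability is therefore at most $C\sum_{j=1}^6H^{j-1}p^j\le CpP^{20}\le CP^{-40}$.
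\item \emph{$|\hat Q_t-Q_t|\le P^{-20}$ for all $t<H$.} By \eqref{eq:bern}, both $\|u\|_{1,r_*}$ and $\|v\|_{1,r_*}$ are at most $CpH\log n\le P^4$. Then $|Q(r_*\zeta)(r_*\zeta)^{-t}|\le eP^8$, and the mean of $Q(r_*\zeta)(r_*\zeta)^{-t}$ over $\zeta\in\T$ is $Q_t$. Apply \eqref{eq:bern} to the points of $\Omega_*$, conditionally on $x$, and then use Lemma~\ref{lem:filter}. The error is at most $C(P^{8-57/2}+\sigma+n^{-2})\log n\le P^{-20}$. The failure probability is at most $n^{-8}$.
\end{itemize}
All the events hold together with probability at least $1-1/(2\Lambda)$.

On these events each $t<H$ has at most one representation $t=\alpha+\beta$ with $\alpha\in A$ and $\beta\in B$. So either $Q_t=0$, or $Q_t=u_\alpha v_\beta$ has modulus at least $P^{-10}$. Thus (Init-1) finds $t_0$ and the set $t_0+\D=(A+B)\cap[0,H)$.

Let $\alpha_0<\alpha_1$ and $\beta_0<\beta_1$ be the two smallest elements of $A$ and of $B$. By \eqref{eq:two}, all four are less than $\ell_0/2$. Choose the labeling for which $\alpha_1-\alpha_0<\beta_1-\beta_0$, so that $d=\alpha_1-\alpha_0$. Put $U=z^{-\alpha_0}u$ and $V=z^{-\beta_0}v$.

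Take $j\in\D$ with $j<L_0$, and write $t_0+j=\alpha+\beta$. If $\alpha=\alpha_0$, then $t_0+j+d=\alpha_1+\beta<H$, so $j+d\in\D$. Conversely, suppose that $j+d\in\D$. Then
$$
\alpha+\beta+\alpha_1-\alpha_0=\alpha'+\beta'\qquad\text{for some }\alpha'\in A,\ \beta'\in B.
$$
This relation must be trivial, so $\{\alpha,\alpha_1\}=\{\alpha',\alpha_0\}$ as multisets, and $\alpha=\alpha_0$. Hence $\sS_G=\supp V_{<L_0}$ and $d'=\beta_1-\beta_0$. The same argument with $d'$ gives $\sS_F=\supp U_{<L_0}$.

We have $Q_{t_0+j}=U_jV_0$ on $\sS_F$ and $Q_{t_0+j}=U_0V_j$ on $\sS_G$. With $\lambda=\gamma V_0$, every coefficient of $(F,G)$ therefore agrees with that of $(\lambda U_{<L_0},\lambda^{-1}V_{<L_0})$ within relative error $3P^{-10}$. The pair $(U_{<L_0},V_{<L_0})$ differs from $(U^{(0)},V^{(0)})$ by at most $Cn^{-4}$ in $\|\cdot\|_{1,r_0}$.

Let $k=p\ell_0\le2P^3$. By \eqref{eq:norms}, the norms of $U_{<L_0}$ and $V_{<L_0}$ lie between $k/(C\Lambda)$ and $Ck$. The normalization in (Init-3) then forces $|\lambda|^{\pm2}\le C\Lambda$, so $\Lambda^{-1}\le|\lambda|\le\Lambda$. Finally,
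$$
\|(F,G)-w_0(\lambda)\|_{1,r_0}\le C\Lambda(kP^{-10}+n^{-4})\le P^{-5}.
$$
This proves the lemma.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma~\ref{lem:filter}, each circle uses at most $CP^3p\ell_i\cdot n\log n/\ell_i=CP^3s\log n$ intensities. The initialization uses at most $CP^{57}n\log n/H\le CP^{54}s$. As $T\le C\log^2n$, we get $m\le P^{60}s$.

Assume the events of Theorem~\ref{thm:local} and Lemma~\ref{lem:init}, including \eqref{eq:norms} and \eqref{eq:two}. They hold together with probability at least $1-1/\Lambda$. Use the labeling given by Lemma~\ref{lem:init}. We claim that on arrival at the $i$-th circle there is $\lambda_i$ with
\begin{equation}\label{eq:inv}
\|(F,G)-w_i(\lambda_i)\|_{1,r_i}\le P^{-5},\qquad \Lambda^{-1}(1-P^{-4})^i\le|\lambda_i|\le\Lambda(1+P^{-4})^i .
\end{equation}
For $i=0$ this is Lemma~\ref{lem:init}. Suppose that it holds for some $i<T$. Since $T\le P$, Theorem~\ref{thm:local} applies. After one step, the distance to $w_i(\lambda_{i+1})$ is at most $P^{-6}$, where $\lambda_{i+1}=\lambda'$ obeys the required bounds. It remains to change the radius and the truncation.
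\begin{itemize}
\item If $i+1<T$, then $1/\ell_i-1/\ell_{i+1}\le1/(\ell_i\log n)$. So $(r_{i+1}/r_i)^j\le e^5$ for all $j<L_i$. Any coefficient added to the target comes from an index $j\ge5\ell_i\log n\ge4\ell_{i+1}\log n$ of $u$ or $v$. These coefficients have total weighted mass at most $C\Lambda n^{-3}$.
\item If $i+1=T$, then $\ell_i\ge n/2$. So $(r_T/r_i)^j\le e^2$ for all $j<n$. Also $L_i=n$, and the target does not change.
\end{itemize}
In both cases the new error is at most $e^5P^{-6}+C\Lambda n^{-3}\le P^{-5}$. This proves \eqref{eq:inv}.

On the last circle, Theorem~\ref{thm:local} gives $E_0\le P^{-4}$ and $E_{q+1}\le8P(\sigma+E_q^2)$. Since $512P^2\sigma\le1$, induction on $q$ shows that
$$
E_q\le16P\sigma+\frac{2^{-2^q}}{16P}.
$$
The target is $(\lambda'U,V/\lambda')$, where $U$ is a shift of $x$ or of $x^*$, $(3\Lambda)^{-1}\le|\lambda'|\le3\Lambda$, and $\|U\|_1=\|V\|_1\ge1$ by \eqref{eq:norms}. As $E_q\le P^{-6}$,
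$$
\sqrt{\|G\|_1/\|F\|_1}=|\lambda'|^{-1}\Big(1+O\big(\Lambda E_q/\|U\|_1\big)\Big).
$$
Therefore
$$
\dist(\hat x,x)\le\Big\|\hat x-\frac{\lambda'}{|\lambda'|}U\Big\|_1\le C\Lambda E_q\le PE_q\le16P^2\sigma+2^{-2^q}.
$$
This proves the theorem.\hfill$\square$

\section{Conclusion}\label{sec:conclusion}
A random sparse signal can be recovered stably and in polynomial time from a number of unmasked Fourier intensities that is nearly linear in its sparsity, and the sparsity may be nearly linear in its length. The $s^2$ cost of computing the whole autocorrelation is thus not inherent to Fourier phase retrieval.

Three questions remain. The logarithmic exponents here are large, and we have not tested the method numerically, so it is open how close one can come to $m=O(s\log n)$ and $s=\Omega(n)$. Our frequencies come in arcs, and we do not know whether independent uniform frequencies suffice. Finally, the method uses the ends of the autocorrelation, which exist only for oversampled data. It says nothing about the periodic problem of crystallography, where experiments indicate a cost exponential in $s^2/n$ \cite{elser}.

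\end{document}
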